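\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Wavefronts of the KPP-Fisher delayed equation\\ up to the critical delay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the traveling fronts $u=\phi(t+x\cdot \mathbf e/c)$, $|\mathbf e|=1$, of the equation
$$u_t(t,x)=\Delta u(t,x)+u(t,x)(1-u(t-\tau,x)),\quad u\ge 0,\ x\in\R^d.$$
Hasik and Trofimchuk conjectured that a front of speed $c\ge2$ exists if and only if $\tau$ does not exceed the Hopf bifurcation value $\tau^\star(c)>\pi/2$, and they proved existence for $\tau\le 3/2$. We prove their conjecture for every $c\ge 3$. We also show that fronts of all speeds $c\ge2$ exist precisely when $\tau\le\pi/2$. Our approach rests on two inequalities between the Fourier coefficients of a positive function and those of its logarithm. In the limit case $c=+\infty$ it gives a proof of Wright's global stability conjecture without computer assistance. The case $2\le c<3$, $\pi/2<\tau\le\tau^\star(c)$ remains open.
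\end{abstract}

\section{Introduction and main results}

The diffusive Hutchinson equation, also called the delayed KPP-Fisher equation,
\begin{equation}\label{pde}
u_t(t,x)=\Delta u(t,x)+u(t,x)(1-u(t-\tau,x)),\quad u\ge0,\ x\in\R^d,
\end{equation}
is a basic model of spatial spread under delayed self-regulation. A function $u=\phi(t+x\cdot\mathbf e/c)$, $|\mathbf e|=1$, solves (\ref{pde}) if and only if
\begin{equation}\label{prof}
\ve\phi''(t)-\phi'(t)+\phi(t)(1-\phi(t-\tau))=0,\qquad \ve:=c^{-2}.
\end{equation}
Such a solution is a \emph{semi-wavefront} if $\phi$ is positive and bounded, $\phi(-\infty)=0$ and $\liminf_{t\to+\infty}\phi(t)>0$. It is a \emph{wavefront} if also $\phi(+\infty)=1$. A non-constant positive periodic solution of (\ref{prof}) will be called a \emph{wave train}.

The linearization of (\ref{prof}) at $1$ first has imaginary eigenvalues $\pm i\omega_*$ when $\tau$ reaches
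\begin{equation}\label{crit}
\tau^\star=\frac{\theta_*}{\omega_*},\qquad\text{where}\quad \omega_*^2+\ve^2\omega_*^4=1,\quad \omega_*>0,\quad \theta_*=\frac\pi2+\arctan(\ve\omega_*).
\end{equation}
Thus $\sin\theta_*=\omega_*$ and $\cos\theta_*=-\ve\omega_*^2$. As a function of $c$, the critical delay decreases from $\tau^\star(2)=1.861\dots$ through $\tau^\star(3)\approx1.691$ to $\tau^\star(+\infty)=\pi/2$.

The monotone wavefronts of (\ref{pde}) are completely understood \cite{GT,KO}, but they exist only for $\tau<0.57$. Oscillating fronts were first obtained by a perturbation method \cite{FHW,FT}, for $\tau\le3/2$ and unspecified large $c$. The whole range of speeds was treated by Hasik and Trofimchuk:

\begin{prop}[\cite{HT1}]\label{HT}
Equation (\ref{pde}) has a semi-wavefront of speed $c$ if and only if $c\ge2$. If $\tau\le1$, each semi-wavefront is a wavefront. If $\tau>\tau^\star(c)$, there is no wavefront of speed $c$.
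\end{prop}

In the same paper they proposed the following criterion. (They state it in terms of the inverse function $c^\star(\tau)$ and the domain of non-monotone fronts.)

\begin{conjecture}[\cite{HT1}]\label{conj}
For $c\ge2$, equation (\ref{pde}) has a wavefront of speed $c$ if and only if $\tau\le\tau^\star(c)$.
\end{conjecture}

Later, in \cite{HT2}, they replaced the condition $\tau\le1$ with $\tau\le3/2$ and observed that no bound independent of $c$ can exceed $\pi/2$. To our knowledge, $3/2$ has remained the best result. Solar and Trofimchuk \cite{ST} proved that the semi-wavefront of a given speed is unique up to translation. Ducrot and Nadin showed that it converges either to $1$ or to a maximal periodic solution. We use their theorem in the following form.

\begin{prop}[\cite{DN}]\label{DN}
Let $c\ge2$ and $\tau>0$. If a semi-wavefront of speed $c$ is not a wavefront, then (\ref{prof}) has a wave train.
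\end{prop}

The difficulty of Conjecture \ref{conj} is already visible at $\ve=0$, where (\ref{prof}) is the delayed logistic equation. Wright \cite{W} proved that its positive solutions tend to $1$ for $\tau\le3/2$, and conjectured the same for $\tau\le\pi/2$. This was settled by B\'anhelyi, Csendes, Krisztin and Neumaier \cite{BCKN} for $\tau\le1.5706$, and by van den Berg and Jaquette \cite{BJ} for the remaining interval. Both proofs rely on validated numerics, as does the recent $37/24$-criterion for equations with negative Schwarzian \cite{DHKT}.

Our main result is the following.

\begin{thm}[Sharp existence criterion for wavefronts]\label{T1}
Suppose that
$$c\ge3,\ \ \tau\le\tau^\star(c)\qquad\text{or}\qquad c\ge2,\ \ \tau\le\pi/2 .$$
Then each semi-wavefront of speed $c$ is a wavefront. In consequence:
\begin{enumerate}
\item Conjecture \ref{conj} is true for every $c\ge3$, including the critical case $\tau=\tau^\star(c)$;
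\item equation (\ref{pde}) has wavefronts of all speeds $c\ge2$ if and only if $\tau\le\pi/2$.
\end{enumerate}
\end{thm}

We deduce it from the next statement, where $\ve=0$ is allowed.

\begin{thm}[Non-existence of wave trains]\label{T2}
Let $\tau>0$. Equation (\ref{prof}) has no wave train if $0\le\ve\le1/9$ and $\tau\le\tau^\star$, or if $0\le\ve\le1/4$ and $\tau\le\pi/2$.
\end{thm}

\begin{cor}[Wright's conjecture, first proved in \cite{BCKN,BJ}]\label{Wr}
If $0<\tau\le\pi/2$, each positive solution of $\phi'(t)=\phi(t)(1-\phi(t-\tau))$ tends to $1$.
\end{cor}

The numerical constants below can be checked with a pocket calculator. We do not know of an earlier proof of Corollary \ref{Wr} with this property.

Theorem \ref{T1} does not settle Conjecture \ref{conj} completely: we have neither proved nor disproved it for $2\le c<3$, $\pi/2<\tau\le\tau^\star(c)$. The reason is the following. We write $\phi(t-\tau)$ as a product of two positive functions of mean $1$. One factor is handled by inequalities which are exact on the first harmonic at small amplitudes. The other is treated as a perturbation, and for $c$ near $2$ it is no longer small.

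Our pointwise estimates refine those of \cite{W,HT2}. The idea of comparing an integral inequality for the nonlinearity with the frequency response of the linear part comes from absolute stability theory, see \cite{ZF}. A different, local analysis of Fourier coefficients appears in \cite{BJ}.

The paper is organized as follows. Section \ref{AP} bounds the amplitude of a wave train and proves Theorem \ref{T2} for $\ve\ge1/9$. Section \ref{PER} bounds its period. The two functional inequalities are established in Section \ref{INEQ} and applied in Section \ref{NE}. Theorem \ref{T1} and Corollary \ref{Wr} are proved in Section \ref{CONV}. The Appendix contains the analysis of the first harmonic.

\section{\emph{A priori} estimates and the case $c\le3$}\label{AP}

Let $0\le\ve\le1/4$ and let $\phi$ be a wave train of minimal period $T$. Define $0\le\lambda\le\mu$ by $\lambda+\mu=1$, $\lambda\mu=\ve$, and put $\gamma=1-2\ve$. With $x=\ln\phi$ and $Y=-x'$, equation (\ref{prof}) becomes
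\begin{equation}\label{ric}
e^{x(t-\tau)}=1+Y+\ve Y^2-\ve Y'=\zeta z-\ve Y',\qquad \zeta:=1+\mu Y,\quad z:=1+\lambda Y .
\end{equation}
For $\ve>0$ we have $Y'<0$ at each zero of $\zeta$, so the periodic function $\zeta$ has no zeros. Since $Y$ has mean zero, $\zeta>0$. This is obvious for $\ve=0$. As $\lambda,2\ve,\gamma\le\mu$, the functions $z$, $1+2\ve Y$ and $1+\gamma Y$ are also positive.

Set $G(Y)=\ln(1+Y+\ve Y^2)$. Since $\gamma\ge1/2$, we have $(1+2\ve Y)(1+\gamma Y)\ge 1+Y+\ve Y^2$, that is, $G'(Y)\ge1/(1+\gamma Y)$. Hence $G(Y)$ has the sign of $Y$ and
\begin{equation}\label{dom}
\gamma|Y|\le|e^{\gamma G(Y)}-1| .
\end{equation}
Put
$$M=\max x,\quad m=-\min x,\quad R=\max Y,\quad S=-\min Y,\quad a=\gamma S\in(0,1),\quad b=\gamma R .$$
At the extrema of $Y$ we have $G(Y)=x(t-\tau)$. Therefore $m,M>0$ and
\begin{equation}\label{ab}
G(R)\le M,\qquad a\le1-e^{-\gamma m},\qquad b\le e^{\gamma M}-1 .
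\end{equation}

The pair $(x,Y)$, or $x$ alone if $\ve=0$, solves a monotone cyclic feedback system with delay. By a theorem of Mallet-Paret and Sell \cite[Theorem 7.1]{MPS}, the components of a non-constant periodic solution of such a system have one maximum and one minimum per minimal period, and are strictly monotone between them. So a period of $x$ consists of one positive and one negative \emph{semicycle}. We denote a semicycle by $[Q,Q']$ and its extremum point by $t_*$. Equation (\ref{ric}) gives $x(t_*)x(t_*-\tau)\le0$, so that $t_*\le Q+\tau$.

The next lemma says that diffusion shortens the effective delay.

\begin{lem}\label{lag}
Set $\bar\tau=\max\{\tau,3/2\}$, $\delta=\ve/(1+2.5\,\ve R)$, $\tau_+=\bar\tau-\ve+\ve^2$ and $\tau_-=\bar\tau-\delta+\delta^2$. Then
\begin{equation}\label{Mm}
\gamma M\le\int_0^{\tau_+}\min\{a,1-e^{-a\eta}\}\,d\eta,\qquad
\gamma m\le\int_0^{\tau_-}\min\{b,e^{b\eta}-1\}\,d\eta ,
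\end{equation}
the second inequality under the condition $b\le1.4$.
\end{lem}

\begin{proof}
Fix a semicycle and put $h(\xi)=G(Y(Q+\tau-\xi))$ for $\xi_0:=Q+\tau-t_*\le\xi\le\tau$. If $\ve=0$, then $h(\xi)=x(Q-\xi)\in[-S\xi,R\xi]$, and (\ref{Mm}) follows by integrating (\ref{dom}). Let $\ve>0$. Then
$$\ve h'(\xi)=(1+2\ve Y)\left(e^{x(Q-\xi)-h(\xi)}-1\right),\qquad h(\xi_0)=0 .$$
Take $l=\ve$ for the positive semicycle and $l=\delta$ for the negative one. Put $\eta(\xi)=\xi-l(1-e^{-\xi/l})$, so that $\xi-\eta=l\eta'$ and $0\le\eta'\le1$.

On the positive semicycle, $x(Q-\xi)\ge-S\xi$ and $0<1+2\ve Y\le1$. So $h<-S\eta$ implies $h'\ge-S\eta'$, and therefore $h\ge-S\eta$. On the negative semicycle, $x(Q-\xi)\le R\xi$, and $h>R\eta$ implies
$$\ve h'\le(1+2\ve R)(e^{R\delta\eta'}-1)\le(1+2\ve R)(e^{R\delta}-1)\eta'\le\ve R\eta' .$$
Here we used $R\delta=2y/(2+y)\le\ln(1+y)$ with $y=\ve R/(1+2\ve R)$. Therefore $h\le R\eta$.

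By (\ref{dom}), in both cases $\gamma|Y|\le f(\eta(\xi))$, where $f$ is the corresponding integrand in (\ref{Mm}). This function is non-decreasing, and $f(\eta)\le1.6\,\eta f(1)$ because $a<1$, respectively $b\le1.4$. Since $d\xi=d\eta+e^{-\xi/l}d\xi$ and $\int_0^\infty\eta e^{-\xi/l}d\xi=l^2/2$, we get
$$\int_0^{\bar\tau}f(\eta(\xi))\,d\xi\le\int_0^{\eta(\bar\tau)}f(\eta)\,d\eta+0.8\,l^2f(1).$$
It remains to note that $1\le\eta(\bar\tau)\le\bar\tau-l+0.2\,l^2$.
\end{proof}

Splitting the first integral in (\ref{Mm}) at $\eta=1$ and computing the second one, we obtain
\begin{equation}\label{poly}
\gamma M\le\left(\tau_+-\tfrac12\right)a-\frac{a^2}6+\frac{a^3}{24},\qquad
\gamma m\le\tau_-b+1-\frac{1+b}{b}\ln(1+b)\le\left(\tau_--\tfrac12\right)b+\frac{b^2}6 .
\end{equation}

\begin{cor}\label{slow}
There is no wave train if $\tau\le3/2$, or if $1/9\le\ve\le1/4$ and $\tau\le\pi/2$.
\end{cor}

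\begin{proof}
In both cases $\tau_+\le3/2$. Hence $\gamma M\le\int_0^{3/2}(1-e^{-\eta})d\eta$ and $b<1.062$. In the second case $1/\delta\le1/\ve+2.66/(1-2\ve)<12.5$, by convexity in $\ve$, so that $\delta-\delta^2>0.073>\pi/2-3/2$. Thus $\tau_-\le3/2$ in both cases.

We conclude by Wright's argument. Let $s=a-a^2/6+a^3/24\le a-a^2/8$. Then $s+2s^2/3<a+a^2/2$, while $b\le e^s-1$ by (\ref{ab}) and (\ref{poly}). Since $(2^n+4)/(6\,n!)\le1/n$ for $n\ge3$,
$$-\ln(1-a)\le b+\frac{b^2}6\le\sum_{n\ge1}\frac{2^n+4}{6\,n!}s^n<\sum_{n\ge1}\frac{a^n}n=-\ln(1-a),$$
a contradiction.
\end{proof}

To prove Theorem \ref{T2}, we may therefore assume from now on that
\begin{equation}\label{range}
0\le\ve\le1/9,\qquad 3/2<\tau\le\tau^\star .
\end{equation}
Then $\lambda<0.12733$, $\mu>0.872$, $\gamma\ge7/9$ and $\kappa:=\lambda/\mu<0.146$. By (\ref{crit}),
\begin{equation}\label{taub}
\theta_*\le1.682,\qquad \tau^\star\le\frac\pi2+\ve+\frac\pi4\ve^2\le\min\left\{1.692,\ \frac\pi2+\lambda\right\}.
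\end{equation}

\begin{lem}\label{ampl}
Under (\ref{range}),
$$M\le0.77,\qquad m\le1.29,\qquad R\le\min\{1.051,\ 1.1\,m,\ 1.37M\},\qquad S\le\min\{0.813,\ 1.185M\}.$$
\end{lem}

\begin{proof}
By (\ref{taub}), $\tau_+\le1.593$, so $\gamma M\le\Phi(a):=1.593-(1-e^{-1.593a})/a$. From $a<1$ we get $\gamma M\le0.797$ and $b\le1.219$. Then $\delta\ge\ve/(1+3.92\ve)$, and (\ref{taub}) gives $\tau_-\le1.621$. Hence $\gamma m\le\Psi(b):=1.621b+1-(1+1/b)\ln(1+b)$. Both $\Phi$ and $\Psi$ are increasing. Using them in turn with (\ref{ab}), we find the following successive upper bounds.
\begin{center}
\begin{tabular}{c|cccccc}
$a$ & 1 & 0.783 & 0.702 & 0.664 & 0.643 & 0.632\\
$\gamma M$ & 0.797 & 0.683 & 0.635 & 0.610 & 0.597 & \\
$b$ & 1.219 & 0.980 & 0.888 & 0.841 & 0.817 & \\
$\gamma m$ & 1.526 & 1.209 & 1.089 & 1.028 & 0.997 &
\end{tabular}
\end{center}
This proves the absolute bounds and, by (\ref{ab}), the bound $R\le1.37M$. Next, (\ref{ab}) and (\ref{poly}) imply
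$$\frac1a\ge\frac1{\gamma m}+\frac12,\qquad \frac1b\ge\frac1{\gamma M}-\frac12,\qquad
\gamma M\le\frac{1.093\,a}{1+0.12\,a},\qquad \gamma m\le\frac{1.121\,b}{1-0.15\,b}.$$
Therefore $1/b\ge1/(1.093\gamma m)$ and $1/a\ge0.892/(\gamma M)-0.08\ge0.844/(\gamma M)$.
\end{proof}

\section{Wave train's period}\label{PER}

\begin{lem}\label{logd}
The function $g=\zeta'/\zeta$ satisfies $-R\le g\le S$.
\end{lem}

\begin{proof}
By (\ref{ric}), $e^{x(t-\tau)}=\zeta(z-\lambda g)$. Take the logarithmic derivative at a critical point of $g$. Since $z'=\kappa\zeta g$, we get $-Y(t-\tau)=g\,[1+\kappa\zeta/(z-\lambda g)]$, and the bracket is at least $1$.
\end{proof}

\begin{lem}\label{period}
Under (\ref{range}), $3.5\le T\le4\tau+1.2$.
\end{lem}

\begin{proof}
By Lemma \ref{ampl}, $T\ge(M+m)(1/S+1/R)\ge(1.185^{-1/2}+1.1^{-1/2})^2>3.5$. We will show that the negative semicycle is shorter than $2\tau+1$ and the positive one is shorter than $2\tau+0.2$.

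We begin with two general estimates. On a semicycle, put $X=|x|$ and $V=X(t_*)$. Suppose that $Q'\ge Q+2\tau+l$, $l>0$. On $J=[Q+\tau,Q+2\tau+l]$ we have $y:=-X'\ge0$. Let $w(t)=1-e^{-(t-Q-\tau)/\ve}$, with $w=1$ if $\ve=0$. Since $w+\ve w'=1$, integration by parts gives
\begin{equation}\label{wt}
\int_Jw\,(y-\ve y')\,dt\le\int_Jy\,dt\le V .
\end{equation}
Next, suppose that $X'\le C$ on $[Q,t_*]$ and that $X'(t_*-s)\le Cs/s_0$ for $0\le s\le s_0$, where $Cs_0<2V$. Let $F$ be increasing and concave, with $F(0)=0$. Write $F(X)=F(X)X'/C+F(X)(1-X'/C)$, and use $F(X)\ge F(V)X/V$ and $X(t_*-s)\ge V-Cs^2/(2s_0)$. This yields
\begin{equation}\label{area}
\int_Q^{t_*}F(X)\,dt\ge\frac1C\int_0^VF(X)\,dX+F(V)\left(\frac{s_0}2-\frac{Cs_0^2}{24V}\right).
\end{equation}

\underline{Step I: the negative semicycle, $l=1$.} Let $F(X)=1-e^{-X}$. By (\ref{ric}), $y-\ve y'\ge F(X(t-\tau))$ on $J$. Since $F(X(Q+s))\le Rs$ and $t_*\le Q+\tau$, inequality (\ref{wt}) gives
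$$m+\ve^2R\ge\int_Q^{t_*+1}F(X)\,dt .$$
As $\zeta(t_*)=1$, Lemma \ref{logd} shows that $X'(t_*-s)\le(e^{Rs}-1)/\mu\le Rs/0.61$ for $0\le s\le0.61$. It also shows that $X(t_*+s)\ge m-Rs^2/(2\mu)$ for $0\le s\le1$. Use (\ref{area}) with $C=R\le1.1m$ and $s_0=0.61$, and add $\int_{t_*}^{t_*+1}F(X)dt\ge F(m)(1-1.1/(6\mu))$. We obtain
\begin{equation}\label{neg}
m+\ve^2R\ge\frac{m-1+e^{-m}}R+1.077(1-e^{-m}).
\end{equation}
If $m\le0.95$, divide (\ref{neg}) by $m$ and use $R\le1.1m$. The left side is less than $1.014$. The right side is bounded below by a decreasing function of $m$ which exceeds $1.034$ at $m=0.95$. If $0.95\le m\le1.29$, then $R\le1.051$ gives $0.013\ge0.1255(1-e^{-m})-0.0486\,m$. Here the right side is concave and exceeds $0.028$ at both endpoints. In either case we have a contradiction.

\underline{Step II: the positive semicycle, $l=0.2$.} Now $y-\ve y'\ge e^{X(t-\tau)}-1-\ve Ry$ on $J$, and $X(Q+s)\le Ss$. So (\ref{wt}) and Lemma \ref{ampl} give
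$$\int_Q^{t_*+0.2}\left(X+\frac{X^2}2\right)dt\le M+\ve RM+\frac{\ve^2S}{1-\ve S}\le1.0161M+0.153M^2 .$$
By Lemma \ref{logd}, $X'(t_*-s)\le Ss/0.872$, and $X(t_*+s)\ge M(1-0.74s^2)$ for $0\le s\le0.2$. Applying (\ref{area}) with $F(X)=X$, $C=S\le1.185M$ and $s_0=0.872$, we get
$$\int_Q^{t_*+0.2}X\,dt\ge(0.8203+0.1980)M,\qquad \int_Q^{t_*+0.2}\frac{X^2}2\,dt\ge\frac{M^3}{6S}+0.09M^2\ge0.23M^2 .$$
This is again a contradiction.
\end{proof}

\section{Two inequalities for positive periodic functions}\label{INEQ}

In this section $p$ is a smooth positive $2\pi$-periodic function with mean value $\av p=1$. We write
$$f_k=\av{fe^{-iks}},\qquad \|f\|^2=\av{f^2},\qquad r=|p_1|,\qquad \Gamma_k=(\ln p)_k\,\overline{p_k}.$$
For $p$ close to $1$ we have $\Gamma_1\approx r^2$. The next two lemmas show that $\Re\Gamma_1$ can fall below $r^2$ only at the expense of the higher harmonics.

The first lemma uses the first Lebedev--Milin inequality \cite[Section 5.1]{D}: $\ln\av{e^f}\le\sum_{k\ge1}k|f_k|^2$ for every smooth real $f$ of mean zero. Taking $f_k=p_k/k$ for $k\ge1$ in the entropy inequality $\av{p\ln p}\ge\av{pf}-\ln\av{e^f}$, we get its well-known dual form
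\begin{equation}\label{LM}
\av{p\ln p}\ge\sum_{k\ge1}\frac{|p_k|^2}k .
\end{equation}
The test function $h$ below is suggested by Szeg\H{o}'s extremal problem \cite{Sz}.

\begin{lem}\label{ent}
Let $r\le0.62$, $|\nu|\le0.8$ and $0\le\beta\le0.41$. Then
$$\Re[(1+i\nu)\Gamma_1]+2\sum_{k\ge2}\Re\Gamma_k\ge\sum_{k\ge1}\frac{|p_k|^2}k+(0.09-\beta)r^4+\frac\beta{\beta+0.41}|p_2|^2 .$$
\end{lem}

\begin{proof}
The left side is affine in $\nu$, so we may assume $|\nu|=0.8$. Put $q=1+2\Re(q_1e^{is})$ with $q_1=(1+i\nu)p_1/2$. Then $B:=|q_1|^2=0.41r^2<0.158$ and $q>0$. The left side equals $\av{p\ln p}-\av{q\ln p}$. In view of (\ref{LM}), it suffices to estimate the second term.

Let $h=|1-c_1e^{is}-c_2e^{2is}|^2$, where $c_1=(1-i\nu)p_1/2$, $c_2=\vartheta p_2$ and $0\le\vartheta\le1/2$. Since $|c_1|+|c_2|<1$, the function $\ln h$ has mean zero and first coefficient $-c_1$. Thus $\av{q\ln h}=-2\Re(c_1\overline{q_1})=-0.18r^2$. A direct calculation gives $\av{ph}\le1-A-D_\vartheta$, where
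$$A=0.59r^2,\qquad D_\vartheta=(2\vartheta-\vartheta^2)|p_2|^2-2\sqrt{0.41}\,\vartheta r^2|p_2| .$$
By Jensen's inequality, $\av{q\ln(ph/q)}\le\ln\av{ph}$. Use this with the given $\vartheta$ if $D_\vartheta\ge0$, and with $\vartheta=0$ otherwise. In both cases
$$-\av{q\ln p}\ge-0.18r^2-\ln(1-A)+D_\vartheta-\av{q\ln q}.$$
Next,
$$\av{q\ln q}=\sum_{n\ge1}\binom{2n}n\frac{B^n}{2n(2n-1)}\le B+\frac{B^2}2+\frac23B^3+\frac54B^4+\frac{14}5\,\frac{B^5}{1-4B}.$$
The sum of the last three terms is at most $0.89B^3+1.07B^4\le A^3/3+A^4/4$. Since $A-B=0.18r^2$ and $(A^2-B^2)/2=0.09r^4$, we conclude that $-\av{q\ln p}\ge0.09r^4+D_\vartheta$. Finally, for $\vartheta=\beta/(\beta+0.41)$ the expression $D_\vartheta+\beta r^4-\vartheta|p_2|^2$ is a perfect square.
\end{proof}

The second lemma is a lower bound for the Fisher information of $p$.

\begin{lem}\label{fish}
Let $p\le2.16$ and $r\le0.62$. Put $\varrho_2=1.305$ and $\varrho_k=0.365k^2-0.31$ for $k\ge3$. Then
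$$\sum_{k\ge1}k^2\,\Re\Gamma_k\ge r^2+\sum_{k\ge2}\varrho_k|p_k|^2 .$$
\end{lem}

\begin{proof}
After a translation, $p=1+f+w$, where $f=2r\cos s$ and $w$ contains the harmonics $|k|\ge2$. The left side equals $\av{p'^2/p}/2$. With $h=f'+w'/4$,
$$\av{p'^2/p}\ge2\av{p'h}-\av{ph^2}=4r^2+\tfrac12\|w'\|^2-\av{pf'^2}-\tfrac12\av{pf'w'}-\tfrac1{16}\av{pw'^2}.$$
Here $\av{pf'^2}=2r^2-2r^2\Re p_2$ and
$$\av{pf'w'}=\av{ff'w'}+\tfrac12\av{fw^2}=4r^2\Re p_2+2r\,\Re\sum_{k\ge2}p_{k+1}\overline{p_k}.$$
The terms with $r^2\Re p_2$ cancel, and we obtain
$$\tfrac12\av{p'^2/p}\ge r^2+\left(\frac12-\frac{2.16}{16}\right)\sum_{k\ge2}k^2|p_k|^2-\frac r2\sum_{k\ge2}|p_k||p_{k+1}| .$$
It remains to use $2|p_k||p_{k+1}|\le|p_k|^2+|p_{k+1}|^2$.
\end{proof}

\section{Non-existence of wave trains for $c\ge3$}\label{NE}

Assume (\ref{range}) and put $\omega=2\pi/T$, $\theta=\omega\tau$. By Lemma \ref{period},
\begin{equation}\label{freq}
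0.788\le\omega\le1.8,\qquad 5\pi/12\le\theta<\pi .
\end{equation}
Fourier coefficients are taken with respect to $s=\omega t$. Define
$$p(t)=\frac{\phi(t-\tau)}{z(t)},\qquad v=\lambda Y,\qquad N=v-\ln(1+v).$$
By (\ref{ric}),
\begin{equation}\label{pdef}
p=1+\mu Y-\ve Y'+\mu N',\qquad \ln p=x(t-\tau)-\lambda Y+N .
\end{equation}
In particular, $\av p=1$. Lemma \ref{ampl} gives $-0.104\le v\le0.134$ and $p\ge e^{-1.29}/1.134>0.24$. Since $p=\zeta-\lambda g\zeta/z$, Lemma \ref{logd} and (\ref{ab}) give $p\le(1+\mu R)(1+\lambda R)\le e^M\le2.16$. The first Fourier coefficient of a real function is at most its oscillation divided by $\pi$. So $r\le0.62$, and both lemmas of Section \ref{INEQ} apply to $p$.

Write $\omega_k=k\omega$ and $E_k=e^{-ik\theta}$ for $k\ge1$. Since $x_k=iY_k/\omega_k$, equations (\ref{pdef}) yield
\begin{equation}\label{Yk}
(1-i\lambda\omega_k)Y_k=p_k/\mu-i\omega_kN_k,
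\end{equation}
\begin{equation}\label{Lk}
(\ln p)_k=K_kp_k+\frac{1+E_k}{1-i\lambda\omega_k}N_k,\qquad K_k:=\frac{iE_k/\omega_k-\lambda}{\mu(1-i\lambda\omega_k)} .
\end{equation}
We first show that $N$ is a small perturbation. If $\ve=0$, then $N=0$ and all terms containing $N$ should be omitted. Set
$$P_0=\sum_{k\ge2}|p_k|^2,\qquad P_1=\sum_{k\ge2}k^2|p_k|^2,\qquad n^2=\sum_{k\ge1}k^2|N_k|^2 .$$

\begin{lem}\label{small}
We have $\ n^2\le\kappa^2(2.83\kappa^2r^4+0.125P_1)\ $ and $\ r|N_1|\le\kappa^2(0.77r^4+1.72P_0+0.054P_1)$.
\end{lem}

\begin{proof}
In this proof primes denote $d/ds$. By (\ref{Yk}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{vk}
|v_k|^2\le\kappa^2|p_k|^2+|N_k|^2 .
\end{equation}
Write $v=f+w$, where $f$ is the first harmonic, and put
$$\rho=|v_1|,\qquad W^2=\sum_{k\ge2}|v_k|^2,\qquad H^2=\sum_{k\ge2}k^2|v_k|^2.$$
The bounds for $v$ give $\rho\le0.076$, $|f|\le0.152$ and $|N_1|\le0.003$.

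From $(1+v)N'=ff'+wf'+vw'$ we get $0.896\,n\le\rho^2+(\rho+0.134)H$. By (\ref{vk}), $\rho^2\le\kappa^2r^2+0.003\,n$ and $H^2\le\kappa^2P_1+n^2$. Hence $0.893\,n\le\kappa^2r^2+0.21H$, and
$$0.797\,n^2\le2\kappa^4r^4+0.0882(\kappa^2P_1+n^2).$$
This proves the first estimate.

Taylor's formula at $f$ gives $|N-f^2/2-fw|\le0.4|f|^3+1.18f^2|w|+0.7w^2$. We have $(f^2)_1=0$, $|(fw)_1|\le\rho W$, $\av{|f|^3}\le3.4\rho^3$ and $\av{f^2|w|}\le\sqrt{12}\,\rho^2W$. Thus $|N_1|\le1.36\rho^3+1.32\rho W+1.4W^2$, and so
$$r|N_1|\le1.36\,r\rho^3+0.528\,r^2\rho^2+(0.825+0.868)W^2 .$$
By (\ref{vk}), $r\rho^3\le\kappa^3r^4+0.009\,r|N_1|$ and $r^2\rho^2\le\kappa^2r^4+0.002\,r|N_1|$. Therefore $r|N_1|\le0.74\kappa^2r^4+1.72W^2$. The second estimate now follows from $W^2\le\kappa^2P_0+n^2/4$.
\end{proof}

Next we consider the higher harmonics. From (\ref{Lk}),
$$\Re K_k=d_k-\frac\kappa2\left|\frac{1+E_k}{1-i\lambda\omega_k}\right|^2,\qquad
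d_k:=\frac{\tau}{\mu(1+\lambda^2\omega_k^2)}\cdot\frac{\sin k\theta}{k\theta}.$$
Since $-\kappa y^2/2+y|N_k|\le|N_k|^2/(2\kappa)$ for all real $y$, it follows that
\begin{equation}\label{tail}
\Re\Gamma_k\le d_k|p_k|^2+|N_k|^2/(2\kappa).
\end{equation}
We claim that
\begin{equation}\label{dk}
d_k\le0.22\qquad\text{for }k\ge3 .
\end{equation}
Indeed, $k\theta>\pi$. If $d_k>0$, then $k\theta>2\pi$, so that $\sin k\theta/(k\theta)\le0.1284$ and $\omega_k^2\ge13.7$. By (\ref{taub}), $d_k\le0.1284(\pi/2+\lambda)/(1-\lambda+11.9\lambda^2)$. This is less than $0.22$, as the corresponding quadratic polynomial has negative discriminant.

For the first harmonic we need the following fact, which is proved in the Appendix. It is here that the exact value of $\tau^\star$ enters.

\begin{lem}\label{first}
Put $\Delta(\sigma)=1-\Re[(1+i\sigma)K_1]$.
\begin{enumerate}
\item If $\theta\ge\theta_*$, then $\Delta(-\lambda\omega)\ge0$.
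\item If $1.38\le\theta\le\theta_*$, then $\Delta(2/3)\ge0$.
\item If $\theta\le1.38$, then $\Delta(2/3)\ge0.025+0.17\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{T2}]
By Corollary \ref{slow} we may assume (\ref{range}). Let $\alpha>0$ and $(1+\alpha)|\sigma|\le0.8$. Add the inequality of Lemma \ref{ent}, with $\nu=(1+\alpha)\sigma$, to $\alpha$ times the inequality of Lemma \ref{fish}. Estimating the left side by (\ref{Lk}) and (\ref{tail}), we obtain
\begin{equation}\label{master}
(1+\alpha)\Delta(\sigma)r^2+(0.09-\beta)r^4+\frac{\beta|p_2|^2}{\beta+0.41}
+\sum_{k\ge2}\left[\frac1k+\alpha\varrho_k-(2+\alpha k^2)d_k\right]|p_k|^2\le\mathcal E,
\end{equation}
where
$$\mathcal E=(1+\alpha)\sqrt{1+\sigma^2}\;|1+E_1|\,r|N_1|+\left(\alpha+\frac12\right)\frac{n^2}{2\kappa}.$$
In each of the cases below, we move $\mathcal E$ to the left and check that $r^4$ and all $|p_k|^2$, $k\ge2$, have positive coefficients. Then $p_k=0$ for all $k\ge1$. By Lemma \ref{small} and (\ref{Yk}), $Y=0$, which is a contradiction.

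\underline{Case I: $\theta\ge\theta_*$.} Take $\alpha=1$, $\beta=0$ and $\sigma=-\lambda\omega$. Then $|\sigma|\le0.23$, $|1+E_1|\le\sqrt2$ and $\Delta(\sigma)\ge0$. Lemma \ref{small} gives
$$\mathcal E\le0.055r^4+0.107P_0+0.018P_1.$$
The coefficient of $r^4$ is positive. So is that of $|p_2|^2$, because $d_2\le0$. For $k\ge3$, by (\ref{dk}), the coefficient is at least $0.127k^2-0.857>0$.

\underline{Case II: $\theta<\theta_*$.} Take $\alpha=1/5$ and $\sigma=2/3$. By (\ref{freq}), $|1+E_1|\le1.587$, and Lemma \ref{small} gives
$$\mathcal E\le\min\{0.041,\ 0.33\lambda\}\,r^4+0.084P_0+0.0091P_1 .$$
For $k\ge3$ the coefficient of $|p_k|^2$ is at least
$$1/k-0.146+0.0639k^2-(2+k^2/5)d_k .$$
It is positive for $k=3$, since $\pi<3\theta<2\pi$ and so $d_3\le0$. It is positive for $k=4$, since $\pi<4\theta\le6.73$ and so $d_4\le0.14$. It is positive for $k\ge5$ by (\ref{dk}).

The coefficient of $|p_2|^2$ is at least
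\begin{equation}\label{two}
0.64+\frac\beta{\beta+0.41}-2.8\,d_2 .
\end{equation}
Note that $\mu(1+\lambda^2\omega_2^2)\ge(1-\lambda)(1+2.48\lambda^2)\ge0.907$.

Suppose first that $\theta\ge1.38$. Then $\sin2\theta/(2\theta)\le0.135$, so $d_2\le0.252$. Take $\beta=0.04$. Then (\ref{two}) exceeds $0.02$, and the coefficient of $r^4$ is at least $0.009$.

Suppose finally that $\theta<1.38$. Lemma \ref{period} gives $0<\pi-2\theta\le1.2\pi/T<\pi/2$ and $T\le7.968$. Hence
$$\frac{\tau\sin2\theta}{2\theta}\le\frac T{4\pi}\sin\frac{1.2\pi}T\le0.289,\qquad d_2\le0.319 .$$
Take $\beta=0.15$. Then (\ref{two}) exceeds $0.01$. Since $1.2r^2\ge3.12r^4$, Lemma \ref{first} shows that the coefficient of $r^4$ is at least $3.12(0.025+0.17\lambda)-0.06-0.33\lambda>0$.
\end{proof}

\section{Convergence of semi-wavefronts}\label{CONV}

\begin{proof}[Proof of Theorem \ref{T1}]
For $\tau>0$, Theorem \ref{T2} and Proposition \ref{DN} show that each semi-wavefront is a wavefront. The case $\tau=0$ is covered by Proposition \ref{HT}. That proposition also provides a semi-wavefront for each $c\ge2$, and excludes wavefronts when $\tau>\tau^\star(c)$. This proves the first consequence. The second one follows because $\tau^\star(c)\to\pi/2$ as $c\to+\infty$.
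\end{proof}

\begin{proof}[Proof of Corollary \ref{Wr}]
By \cite[Theorem 3.1]{BCKN}, whose proof is analytic, the equilibrium $1$ attracts all positive solutions of the delayed logistic equation if and only if there is no slowly oscillating periodic solution. Apply Theorem \ref{T2} with $\ve=0$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{first}}

A direct calculation from (\ref{Lk}) gives
\begin{equation}\label{Sig}
\Delta(\sigma)=\frac{\Sigma}{\mu\omega(1+\lambda^2\omega^2)},\qquad
\Sigma:=(\sigma+\lambda\omega)(\cos\theta+\ve\omega^2)-(1-\sigma\lambda\omega)(\sin\theta-\omega).
\end{equation}
Recall that $\omega=\theta/\tau\ge\theta/\tau^\star$.

(1) For $\theta_*\le\theta<\pi$ we have $\sin\theta/\theta\le\sin\theta_*/\theta_*=1/\tau^\star$. Thus $\sin\theta\le\omega$, and $\Sigma\ge0$ for $\sigma=-\lambda\omega$.

(2) Let $\sigma=2/3$ and $L=(\sigma+\lambda\omega)/(1-\sigma\lambda\omega)$. Here $0.815\le\omega\le1.122$, so that $2/3+1.177\lambda\le L<1$. We have $\Sigma\ge(1-\sigma\lambda\omega)\Lambda(\theta)$, where, with $L$ kept fixed,
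$$\Lambda(y)=L\left(\cos y+\ve(y/\tau^\star)^2\right)-\sin y+y/\tau^\star .$$
This function is convex on $[1.38,\theta_*]$, and $\Lambda(\theta_*)=0$. So it suffices to check that
$$\tau^\star\Lambda'(\theta_*)=1+\ve\omega_*\theta_*-L(\theta_*-2\ve\omega_*)\le0 .$$
By (\ref{crit}) and (\ref{taub}),
$$\frac{1+\ve\omega_*\theta_*}{\theta_*-2\ve\omega_*}\le\frac{1+1.682\,\ve}{\pi/2-1.01\,\ve}\le0.637+1.6\,\ve .$$
The last inequality holds at $\ve=0$ and $\ve=1/9$, and hence between them by convexity. Finally, $\ve=\lambda-\lambda^2$ gives
$$L-0.637-1.6\,\ve\ge0.0296-0.423\lambda+1.6\lambda^2>0 .$$

(3) For $\sigma=2/3$,
$$\Sigma=\tfrac23\cos\theta-\sin\theta+\omega\left[1+\lambda\left(\cos\theta+\tfrac23\sin\theta\right)\right]+\lambda^2\omega^2\left(\mu\omega-\tfrac23\right).$$
The last term is non-negative by (\ref{freq}). On $[5\pi/12,1.38]$ we have $\cos\theta+\frac23\sin\theta\ge0.844$. By (\ref{taub}),
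$$\omega(1+0.844\lambda)\ge\theta\,\frac{1+0.844\lambda}{\pi/2+\lambda}\ge\frac{2\theta}\pi(1+0.19\lambda)\ge\frac{2\theta}\pi+0.158\lambda .$$
The function $\frac23\cos\theta-\sin\theta+2\theta/\pi$ decreases on this interval and exceeds $0.023$ at $\theta=1.38$. Thus $\Sigma\ge0.023+0.158\lambda$. The denominator in (\ref{Sig}) is at most $\omega\le1.38/1.5=0.92$, and the assertion follows. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{BCKN} B. B\'anhelyi, T. Csendes, T. Krisztin, A. Neumaier, Global attractivity of the zero solution for Wright's equation, SIAM J. Appl. Dyn. Syst. 13 (2014) 537--563.

\bibitem{BJ} J.B. van den Berg, J. Jaquette, A proof of Wright's conjecture, J. Differential Equations 264 (2018) 7412--7462.

\bibitem{DHKT} M. D\'iaz, K. Has\'ik, J. Kopfov\'a, S. Trofimchuk, Global stability of Wright-type equations with negative Schwarzian, arXiv:2502.15965.

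\bibitem{DN} A. Ducrot, G. Nadin, Asymptotic behaviour of travelling waves for the delayed Fisher-KPP equation, J. Differential Equations 256 (2014) 3115--3140.

\bibitem{D} P.L. Duren, Univalent Functions, Springer, New York, 1983.

\bibitem{FHW} T. Faria, W. Huang, J. Wu, Travelling waves for delayed reaction-diffusion equations with global response, Proc. R. Soc. A 462 (2006) 229--261.

\bibitem{FT} T. Faria, S. Trofimchuk, Positive travelling fronts for reaction-diffusion systems with distributed delay, Nonlinearity 23 (2010) 2457--2481.

\bibitem{GT} A. Gomez, S. Trofimchuk, Monotone traveling wavefronts of the KPP-Fisher delayed equation, J. Differential Equations 250 (2011) 1767--1787.

\bibitem{HT1} K. Hasik, S. Trofimchuk, Slowly oscillating wavefronts of the KPP-Fisher delayed equation, Discrete Contin. Dyn. Syst. 34 (2014) 3511--3533; arXiv:1206.0484.

\bibitem{HT2} K. Hasik, S. Trofimchuk, An extension of Wright's 3/2-theorem for the KPP-Fisher delayed equation, Proc. Amer. Math. Soc. 143 (2015); arXiv:1302.1132.

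\bibitem{KO} M.K. Kwong, C. Ou, Existence and nonexistence of monotone traveling waves for the delayed Fisher equation, J. Differential Equations 249 (2010) 728--745.

\bibitem{MPS} J. Mallet-Paret, G.R. Sell, The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems with delay, J. Differential Equations 125 (1996) 441--489.

\bibitem{ST} A. Solar, S. Trofimchuk, A simple approach to the wave uniqueness problem, J. Differential Equations 266 (2019); arXiv:1808.04857.

\bibitem{Sz} G. Szeg\H{o}, Orthogonal Polynomials, 4th ed., Amer. Math. Soc., Providence, 1975.

\bibitem{W} E.M. Wright, A non-linear difference-differential equation, J. Reine Angew. Math. 194 (1955) 66--87.

\bibitem{ZF} G. Zames, P.L. Falb, Stability conditions for systems with monotone and slope-restricted nonlinearities, SIAM J. Control 6 (1968) 89--108.

\end{thebibliography}

\end{document}
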